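\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{defn}[equation]{Definition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\X{\mathscr X}
\newcommand\Y{\mathscr Y}
\newcommand\W{\mathscr W}
\newcommand\Ld{\mathscr L}
\newcommand\M{\mathscr M}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\an}{an}
\DeclareMathOperator{\hyb}{hyb}
\DeclareMathOperator{\NA}{NA}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\red}{red}
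\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\CPSH}{CPSH}
\DeclareMathOperator{\xdiv}{div}

\title{Degenerations of the Kähler-Ricci flow and the minimal model program}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X$ be an algebraic one-parameter degeneration of polarized complex manifolds, and run the Kähler-Ricci flow on each of its fibers. We determine the limit of these flows as the fiber degenerates. If the initial potentials converge on the hybrid space to a continuous plurisubharmonic metric, then so do the potentials at all later times, and their limit is an explicit non-archimedean envelope.

When the initial metric comes from a log canonical model, this non-archimedean flow is the relative minimal model program with scaling, and the error on the potentials is $O(\log|\log|t||)$. If moreover the central fiber is reduced, the flows converge smoothly on the regular part of the successive central fibers, with no loss of volume. The limit is a Kähler-Ricci flow which passes through the divisorial contractions and flips of the total space.
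\end{abstract}
\maketitle

\section*{Introduction}
The Kähler-Ricci flow has come to be regarded as the analytic form of the Minimal Model Program (MMP). After the work of Tsuji \cite{Tsu}, Tian-Zhang \cite{TZ} and Cascini-La Nave \cite{CL}, Song and Tian \cite{ST17} constructed a weak flow which crosses the divisorial contractions and flips of a projective variety, in the order prescribed by the MMP with scaling. Weak flows on singular varieties were further developed in \cite{GLZ} and, for log canonical singularities, in \cite{CGLS}.

The MMP has a second use, which is to produce limits in moduli problems. One then runs it on the total space of a degeneration, where it modifies only the central fiber. For instance, Li and Xu \cite{LX} showed that on a degeneration of Fano manifolds the MMP with scaling decreases the Donaldson-Futaki invariant, much as the flow decreases the K-energy. The analytic meaning of these surgeries is less clear, since the flow on each nearby fiber stays smooth while they take place. This raises the problem of finding the limit of the Kähler-Ricci flow in a degenerating family. Its elliptic counterpart, for Kähler-Einstein metrics of negative curvature, was studied in \cite{Tia}, \cite{Song}, \cite{DGG}, \cite{PS}, and involves a single model of the degeneration. As far as we know the parabolic problem, in which the model has to change with time, has remained open. We solve it here in all dimensions, with no assumption on the canonical bundle.

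Let $X$ be a smooth projective family of $n$-dimensional manifolds over a punctured algebraic curve, and let $t$ be a parameter at the puncture. We write $K$ for the relative canonical bundle and fix a relatively ample line bundle $L$. Given smooth, positively curved metrics $\phi_t$ on $L_{|X_t}$, we consider the metrics $\phi_{t,s}$ on $(L+sK)_{|X_t}$ solving
$$\partial_s\phi_{t,s}=\log(dd^c\phi_{t,s})^n,\qquad \phi_{t,0}=\phi_t .$$
The forms $\omega_{t,s}=dd^c\phi_{t,s}$ then satisfy $\partial_s\omega_{t,s}=-\Ric(\omega_{t,s})$. Let $T\in(0,+\infty]$ be the supremum of the $s$ for which $L+sK$ is ample on the generic fiber. If $S<T$, the flow exists on $[0,S]$ for all small $t\ne0$, by \cite{TZ}.

The hybrid space $X^{\hyb}$ fills in the family at $t=0$ with the Berkovich space $X^{\an}$ of $X$ over $\C((t))$. It gives a meaning to the convergence of potentials after division by
$$\lambda:=-\log|t|^2,$$
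see definition \ref{def conv}. On the set $X^{\xdiv}\subset X^{\an}$ of divisorial points, the bundle $K$ carries a canonical metric $A$, which records log discrepancies.

\begin{thmA}
Assume that the $\phi_t$ converge on $X^{\hyb}$ to a continuous psh metric $\phi^{\NA}$ on $L^{\an}$. Then for $s\in[0,T)$ the envelope
$$\phi_s^{\NA}:=\sup\{\psi\in\CPSH(L+sK)\;:\;\psi\le\phi^{\NA}+sA\text{ on }X^{\xdiv}\}$$
is a continuous psh metric, and $\phi_{t,s}$ converges to it on $X^{\hyb}$, locally uniformly in $s$. The measures $\omega_{t,s}^n$ converge weakly on $X^{\hyb}$ to $\MA(\phi_s^{\NA})$.
\end{thmA}

No positivity or regularity in the direction of $t$ is required. Over a trivially valued field, envelopes of this kind were introduced by Xia \cite{Xia}. Darvas and Zhang \cite{DZ} proved that they are continuous, and that they compute the slope of the energy of solutions to Aubin-Yau equations along a geodesic ray. On a fixed manifold, Berman and Lu \cite{BL} obtained a family of envelopes as a singular limit of twisted Kähler-Ricci flows, and log discrepancies enter the bounds of \cite{DGL} on the decay of singularities along the flow.

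We next turn to initial data coming from a model. By a \emph{polarized lc model} we mean a $\Q$-factorial model $\X$ of $X$ such that $(\X,\X_{0,\red})$ is log canonical, together with an ample $\Q$-line bundle $\Ld$ extending $L$. For example, $\X$ can be a simple normal crossing model. We set $K^{\log}_{\X}=K_{\X/B}+\X_{0,\red}-\X_0$, where $B$ is the base curve, and we write $(\X^{(s)},\Ld^{(s)})$ for the ample model of $\Ld+sK^{\log}_{\X}$ over $B$. These are the models produced by the MMP with scaling of $\Ld$. They change only at a discrete set of rational times, which we call \emph{surgery times}.

\begin{thmB}
Let $(\X,\Ld)$ be a polarized lc model, and let $\phi_t$ be the restriction to $X_t$ of a smooth metric $\phi$ on $\Ld$ whose curvature is a Kähler form. Then $\phi_s^{\NA}$ is the model metric of $\Ld^{(s)}$. More precisely, for $S<T$ there are continuous metrics $\chi_s$ on $\Ld^{(s)}$, piecewise affine in $s\in[0,S]$, and a constant $C$ such that
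$$-2ns\log\lambda-C\le\phi_{t,s}-\chi_s\le C$$
on $X_t$, for all $s\in[0,S]$ and all small $t\neq 0$.
\end{thmB}

The order $\log\lambda$ cannot be improved in general, see remark \ref{rem sharp}. Finally we describe the limit of the Kähler metrics themselves. Let $U_s$ be the smooth locus of the central fiber of $\X^{(s)}$, from which we remove the center of the surgery when $s$ is a surgery time.

\begin{thmC}
In the setting of theorem B, assume that $\X_0$ is reduced. As $t\to0$, the metrics $\phi_{t,s}$ converge in $\mathcal C^\infty$ near every point $(x,s)$ with $0<s<T$ and $x\in U_s$. The limit $\phi_{0,s}$ defines a Kähler-Ricci flow $\omega_{0,s}$, and it tends to $\phi$ locally uniformly on $U_0$ as $s\to0$. For every component $D$ of the central fiber of $\X^{(s)}$ we have
$$\int_{U_s\cap D}\omega_{0,s}^n=\big((\Ld^{(s)})^n\cdot D\big).$$
In particular $(U_s,\omega_{0,s})$ and $(X_t,\omega_{t,s})$ have the same volume.
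\end{thmC}

The surgeries of the relative MMP are thus realized by limits of smooth flows. In general the limit is not obtained by running the flow separately on the components of $\X_0$, viewed as log canonical pairs. The time at which one component is modified can depend on the volume of its neighbours, as example \ref{ex curve} shows. We do not address Gromov-Hausdorff convergence.

The proof rests on two bounds. The maximum principle bounds $\phi_{t,s}$ from above by a metric on $\Ld+sK^{\log}_{\X}$, and an argument of Hartogs type improves this to a metric on the ample model. For the lower bound we join time $0$ to time $s$ by a single affine subsolution, so that we never have to follow the flow through the intermediate surgeries.

\smallskip
\noindent\textbf{Notation and conventions.} Tensor products of line bundles, and of metrics, are written additively. The weight of a Hermitian metric in a frame $e$ is $-\log\|e\|^2$, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A volume form $\mu$ defines a metric $\log\mu$ on the canonical bundle, and a metric $\kappa$ on the canonical bundle defines a volume form $e^\kappa$. Positivity of line bundles is relative to the base. Estimates are made over a small closed disk on which $\lambda\ge1$. The positive constants $c,C$ may change from line to line, and never depend on $t$ or on $s\in[0,S]$.

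\smallskip
\noindent\textbf{Organization of the paper.} Section \ref{sec hyb} contains background on models and hybrid spaces. In section \ref{sec MMP} we identify the envelope of theorem A with the MMP with scaling. Section \ref{sec est} contains the estimates on potentials and the proofs of theorems A and B. In section \ref{sec smooth} we prove theorem C and give examples. A version of the maximum principle is proved in the appendix.

\section{Hybrid spaces}\label{sec hyb}
\subsection{Models and non-archimedean metrics}
Let $B$ be a smooth complex algebraic curve and $t$ a local parameter at a point $0\in B$. We shrink $B$ around $0$ whenever convenient. Throughout, $X\to B\setminus\{0\}$ is smooth and projective, with connected fibers of dimension $n\ge1$.

A \emph{model} of $X$ is a normal variety $\X$, flat and projective over $B$, which extends $X$. It is \emph{snc} if $\X$ is smooth and the central fiber $\X_0$ has simple normal crossing support. Divisors supported on $\X_0$ are called vertical. A component $E$ of $\X_0$, of multiplicity $b_E$, defines a \emph{divisorial} point $v_E=b_E^{-1}\ord_E$ of $X^{\an}$.

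Let $M$ be an $\R$-line bundle on $X$. An extension $\M$ of $M$ to a model defines a continuous \emph{model metric} $\phi_{\M}$ on $M^{\an}$, which is unchanged by pull-back to a higher model. For a vertical $\R$-Cartier divisor $G$ we have $\phi_{\M+G}(v)=\phi_{\M}(v)+v(G)$.

When $M$ is ample, $\CPSH(M)$ denotes the set of uniform limits of metrics $\phi_{\M}$ with $\M$ nef on the central fiber. These are the continuous psh metrics of \cite{BFJ16}. Models over $\C[[t]]$ give the same class, since each of them is dominated by a vertical blow-up of a model over $B$. The Monge-Ampère operator is continuous on $\CPSH(M)$ for uniform convergence, and
$$\MA(\phi_{\M})=\sum_E b_E(\M^n\cdot E)\,\delta_{v_E},$$
see \cite{BFJ15}.

\begin{lem}\label{lem dense}
Every metric in $\CPSH(L)$ is a uniform limit of metrics $\phi_{\Ld}$, with $\Ld$ an ample $\Q$-line bundle on an snc model.
\end{lem}
\begin{proof}
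It is enough to approximate $\phi_{\M}$ with $\M$ nef. Start from a model on which $L$ has an ample extension, and blow up vertical ideals. We obtain an snc model which carries both $\M$ and an ample extension $\mathscr A$ of $L$. The bundle $(1-\eps)\M+\eps\mathscr A$ is ample, and adding a small vertical divisor makes it rational.
\end{proof}

If $p:\Y\to\X$ is a morphism of models, with $\Y$ snc and $(\X,\X_{0,\red})$ log canonical, then
\begin{equation}\label{eq disc}
K^{\log}_{\Y}=p^*K^{\log}_{\X}+\sum_E a_EE,
\end{equation}
where $a_E\ge0$ is the log discrepancy of the component $E$ of $\Y_0$ with respect to $(\X,\X_{0,\red})$.

\begin{defn}
For $v\in X^{\xdiv}$ we set $A(v)=\phi_{K^{\log}_{\Y}}(v)$, where $\Y$ is any snc model such that $v$ comes from a component of $\Y_0$.
\end{defn}
By \eqref{eq disc} this does not depend on $\Y$, and $A\ge\phi_{K^{\log}_{\Y}}$ on $X^{\xdiv}$ for every snc model $\Y$. It is the restriction to divisorial points of Temkin's metric \cite{Tem}, in the normalization of \cite{BJ}.

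\subsection{Convergence of metrics}
We refer to \cite{BJ}, \cite{Fav}, \cite{PS} for the construction of $X^{\hyb}$. It is a compact space over a closed disk, with fiber $X_t$ over $t\neq0$ and fiber $X^{\an}$ over $0$. Let $G$ be a vertical Cartier divisor on a model, $\sigma_G$ its canonical section, and $|\cdot|$ a continuous metric on $\mathcal O(G)$. Then the function $-\lambda^{-1}\log|\sigma_G|^2$ extends continuously to $X^{\hyb}$, with value $v(G)$ at $v\in X^{\an}$. This shows that the next definition does not depend on the choice of $(\M,\psi)$.

\begin{defn}\label{def conv}
Let $\psi$ be a continuous Hermitian metric on an extension $\M$ of $M$. A family of continuous metrics $\phi_t$ on $M_{|X_t}$ converges on $X^{\hyb}$ to a metric $\phi^{\NA}$ on $M^{\an}$ if the function equal to $\lambda^{-1}(\phi_t-\psi)$ on $X_t$, and to $\phi^{\NA}-\phi_{\M}$ on $X^{\an}$, is continuous at every point of $X^{\an}$.
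\end{defn}

For metrics on $L+sK$ we take a reference metric which is affine in $s$, and local uniformity in $s$ means joint continuity at every point of $X^{\an}\times[0,T)$. By compactness of $X^{\hyb}$, two convergent families satisfy
\begin{equation}\label{eq limsup}
\limsup_{t\to0}\lambda^{-1}\sup_{X_t}|\phi_t-\phi'_t|\le\sup_{X^{\an}}|\phi^{\NA}-\phi'^{\NA}|.
\end{equation}

\begin{lem}\label{lem MA}
Let $M$ be an ample $\R$-line bundle, and let $\phi_t$ be continuous psh metrics on $M_{|X_t}$ converging to $\phi^{\NA}\in\CPSH(M)$. Then $(dd^c\phi_t)^n\to\MA(\phi^{\NA})$ weakly on $X^{\hyb}$.
\end{lem}
\begin{proof}
Assume first that $\phi_t$ is the restriction of a positive linear combination $\psi$ of Fubini-Study metrics, attached to very ample line bundles on a model. For rational coefficients the statement is Favre's theorem \cite[thm.~4.2]{Fav}, in the form given in \cite[\S4.4]{PS}: the fiberwise Monge-Ampère measures of a continuous psh hybrid metric on an ample line bundle are weakly continuous. Real coefficients follow, since both sides are polynomial in them.

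In general, the proof of lemma \ref{lem dense} and \eqref{eq limsup} give, for any $\eps>0$, such a $\psi$ with $|\phi^{\NA}-\psi^{\NA}|\le\eps$ and $|\phi_t-\psi|\le2\eps\lambda$ for small $t$. By \cite[\S2.3]{PS}, differences of hybrid Fubini-Study metrics are dense in $\mathcal C^0(X^{\hyb})$. On $X_t$, such a function has the form $f=\lambda^{-1}(\psi'_t-\psi''_t)$, where $\psi'_t,\psi''_t$ are continuous psh metrics on the restriction of a fixed line bundle $M'$. Integration by parts yields
$$\Big|\int_{X_t}f\,\big((dd^c\phi_t)^n-(dd^c\psi)^n\big)\Big|\le 2n\,(M'\cdot M^{n-1})\,\lambda^{-1}\sup_{X_t}|\phi_t-\psi|\le C\eps .$$
We conclude by letting $t\to0$ and then $\eps\to0$.
\end{proof}

\section{The minimal model program with scaling}\label{sec MMP}
\subsection{The set-up}
We fix a polarized lc model $(\X,\Ld)$ and a rational number $S\in(0,T)$. The following proposition gathers what we need from birational geometry.

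\begin{prop}\label{prop MMP}
There exist an snc model $p:\Y\to\X$, rational numbers $0=s_0<\dots<s_k=S$, and decompositions
$$p^*\Ld+sK^{\log}_{\Y}=P_s+N_s,\qquad s\in[0,S],$$
with the following properties.
\begin{enumerate}
\item The divisor $N_s$ is effective and vertical. It is affine in $s$ on each $[s_i,s_{i+1}]$, rational for rational $s$, and $N_0=0$.
\item The bundle $P_s$ is the pull-back of an ample $\R$-line bundle $\Ld^{(s)}$ by a morphism of models $q_s:\Y\to\X^{(s)}$. On each $(s_i,s_{i+1})$ the model $\X^{(s)}$ is constant, and dominates $\X^{(s_i)}$ and $\X^{(s_{i+1})}$.
\item For $s,s'\in[s_i,s_{i+1}]$, the divisor $N_{s'}$ is $q_s$-exceptional. So is every $p$-exceptional divisor.
\item For $0\le s<a\le S$ we have $N_s\le\frac saN_a$, and a component of $\Y_0$ which is not contracted by $q_a$ is not contracted by $q_s$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\Ld_s=\Ld+sK^{\log}_{\X}$, and shrink $B$ so that $\Ld_S$ is ample on $X$. As $X$ is smooth, the pair $(\X,\X_{0,\red}-\eps\X_0)$ is klt for small rational $\eps>0$. Adding to the boundary a general effective divisor $\Q$-linearly equivalent to $S^{-1}\Ld$, we get a klt pair $(\X,\Delta)$ with $\Delta$ big and $K_{\X}+\Delta\sim_{\Q,B}S^{-1}\Ld_S$.

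By \cite[cor.~1.4.2]{BCHM}, the MMP with scaling exists and terminates for a $\Q$-factorial klt pair with big boundary. We run it with scaling of a multiple of $\Ld$. Every contracted ray is $\Ld_S$-negative, so every step takes place in the central fiber. We obtain rational numbers $s_i$ and birational contractions $\X\dashrightarrow\X^i$ of models such that, for $s\in[s_i,s_{i+1}]$, the contraction is $\Ld_s$-non-positive and the transform of $\Ld_s$ on $\X^i$ is nef. For rational $s$ this transform is semi-ample, by the basepoint-free theorem \cite[thm.~3.24]{KM}.

Let $\Y$ be an snc model dominating $\X$ and all the $\X^i$, and let $P_s$ be the pull-back of the above transform. The two definitions of $P_{s_i}$ agree, because the steps performed at time $s_i$ are $\Ld_{s_i}$-trivial. We have
$$N_s=(p^*\Ld_s-P_s)+s(K^{\log}_{\Y}-p^*K^{\log}_{\X}).$$
Both terms are effective and exceptional over $\X^i$, by non-positivity and by \eqref{eq disc} respectively. Let $q_s$ be the contraction defined by $P_s$. It factors through $\X^i$, and for $s\in(s_i,s_{i+1})$ it contracts exactly the curves on which both $P_{s_i}$ and $P_{s_{i+1}}$ are trivial. This proves (1), (2) and (3).

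For (4), we use the identity
$$N_s-\tfrac saN_a=(1-\tfrac sa)P_0+\tfrac saP_a-P_s .$$
The right-hand side is $q_s$-nef, and the push-forward of the left-hand side by $q_s$ is $\le0$. The negativity lemma \cite[lem.~3.39]{KM} gives $N_s\le\frac saN_a$. If $D$ is not contracted by $q_a$, then $P_{a|D}$ is big and $D$ is not a component of $N_a$. The same identity shows that $P_{s|D}$ is big, so $D$ is not contracted by $q_s$.
\end{proof}

The pair $(\X^{(s)},\Ld^{(s)})$ is the ample model of $\Ld+sK^{\log}_{\X}$, and it does not depend on the choices made above, nor on $S$.

\subsection{The non-archimedean flow}
For $\phi^{\NA}\in\CPSH(L)$ we write $\Env_s(\phi^{\NA})$ for the envelope of theorem A. This operator is increasing and commutes with the addition of constants. It is therefore $1$-Lipschitz for the sup norm.

\begin{prop}\label{prop env}
For $s\in[0,S]$ we have $\Env_s(\phi_{\Ld})=\phi_{\Ld^{(s)}}$.
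\end{prop}
\begin{proof}
Since $N_s\ge0$, we have on $X^{\xdiv}$
$$\phi_{\Ld^{(s)}}=\phi_{P_s}\le\phi_{\Ld}+s\phi_{K^{\log}_{\Y}}\le\phi_{\Ld}+sA .$$
Hence $\phi_{\Ld^{(s)}}\le\Env_s(\phi_{\Ld})$. As $N_s$ is $q_s$-exceptional, the displayed inequalities are equalities at $v_D$ for each component $D$ of $\X^{(s)}_0$.

Conversely, let $\psi$ be a competitor in the envelope, and choose a nef $\M$ with $|\psi-\phi_{\M}|\le\eps$. We may assume that $\M$ lives on a model $q:\Y'\to\X^{(s)}$. The vertical divisor $G=\M-q^*\Ld^{(s)}-\eps\Y'_0$ is $q$-nef, and $q_*G\le0$ by the equalities just noted. The negativity lemma gives $G\le0$, so that $\psi\le\phi_{\Ld^{(s)}}+2\eps$.
\end{proof}

\section{Estimates on the potentials}\label{sec est}
\subsection{The flow on a single fiber}
In this subsection $t\ne0$ is fixed and dropped from the notation. We write $\Box=\partial_s-\tr_{\omega_s}dd^c$ for the heat operator, and recall three standard facts.

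The first is the comparison principle. If $w_s$ is a smooth family of positively curved metrics on $L+sK$, with $\partial_sw_s\le\log(dd^cw_s)^n$ and $w_0\le\phi_0$, then $w_s\le\phi_s$. In particular two solutions satisfy
\begin{equation}\label{eq contr}
\sup|\phi_s-\phi'_s|\le\sup|\phi_0-\phi'_0|.
\end{equation}

Second, for $s>s'$ we have
\begin{equation}\label{eq vol}
\log\omega_s^n\le\frac{\phi_s-\phi_{s'}}{s-s'}+n .
\end{equation}
Indeed the function $f=(s-s')(\partial_s\phi_s-n)-\phi_s+\phi_{s'}$ vanishes at $s=s'$ and satisfies $\Box f=-\tr_{\omega_s}\omega_{s'}\le0$.

The third is the parabolic Schwarz lemma \cite{ST07}. If $\omega_{\FS}$ is the restriction of the Fubini-Study form under an embedding in $\mathbb P^N$, then
\begin{equation}\label{eq schwarz}
\Box\log\tr_{\omega_s}\omega_{\FS}\le C\tr_{\omega_s}\omega_{\FS},
\end{equation}
where $C$ depends only on the curvature of $\mathbb P^N$.

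All our lower bounds come from the next lemma. Affine subsolutions of this type are classical, compare \cite{BL}.

\begin{lem}\label{lem affine}
Let $\tilde\phi\le\phi_0$ be a smooth positively curved metric on $L$. Let $s>0$, and let $\xi$ be a smooth psh metric on $L+sK$ such that $\xi\le\tilde\phi+s\log(dd^c\tilde\phi)^n$. Then $\phi_s\ge\xi-ns$.
\end{lem}
\begin{proof}
For $r\in[0,s)$ set
$$w_r=(1-\tfrac rs)\tilde\phi+\tfrac rs\,\xi+n\int_0^r\log(1-\tfrac us)\,du .$$
This is a metric on $L+rK$ with $dd^cw_r\ge(1-\frac rs)dd^c\tilde\phi$, and
$$\partial_rw_r=\frac{\xi-\tilde\phi}s+n\log(1-\tfrac rs)\le\log(dd^cw_r)^n .$$
Hence $w_r\le\phi_r$, and we let $r\to s$.
\end{proof}

\subsection{Reference metrics}\label{sec ref}
Until the proof of theorem A we work in the setting of theorem B, with the notation of prop. \ref{prop MMP}. We view $\phi$ as a smooth semi-positive metric on $p^*\Ld$, and we fix a smooth metric $\kappa$ on $K^{\log}_{\Y}$.

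Write $\Y_0=\sum_jb_jE_j$. We set $h_j=\log|\sigma_{E_j}|^2$, for smooth metrics on the $\mathcal O(E_j)$ scaled so that $h_j\le0$. The forms $dd^ch_j$ extend smoothly from $X$ to $\Y$. Since $\sum_jb_jh_j=-\lambda+O(1)$, we have $h_j\ge-C\lambda$ on $X_t$.

As $\X$ is $\Q$-factorial, there is an effective $p$-exceptional $\Q$-divisor $F$ such that $p^*\Ld-F$ is ample \cite[lem.~2.62]{KM}. We choose a smooth metric $\psi$ on this bundle whose curvature $\omega_{\Y}$ is a Kähler form on $\Y$. On $X$, the function $\psi-\phi$ is bounded from above, and we normalize $\psi$ so that $\psi\le\phi$.

We call \emph{nodes} the $s_i$ and the midpoints of the intervals $[s_i,s_{i+1}]$. We set $\chi_0=\phi$. For a node $a>0$, we let $\chi_a$ be the Fubini-Study metric on $\Ld^{(a)}$ given by a projective embedding of $\X^{(a)}$ over $B$. Interpolating affinely between consecutive nodes, we get continuous metrics $\chi_s$ on $\Ld^{(s)}$, which are smooth and semi-positive as metrics on $P_s$. Writing $N_s=\sum_jm_j(s)E_j$, we have on $X$
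\begin{equation}\label{eq chi}
\chi_s=\phi+s\kappa+\sum_jm_j(s)h_j+O(s).
\end{equation}
In particular $\chi_s$ converges on $X^{\hyb}$ to $\phi_{\Ld^{(s)}}$, uniformly in $s$. Different choices of $S$, of $\Y$ and of the embeddings change $\chi_s$ by $O(s)$.

Finally, given a component $D$ of $\Y_0$ which is not $p$-exceptional, we write $\sum'$ for sums over the $j$ with $E_j\ne D$, and we set
$$H=1-\sum\nolimits'h_j,\qquad \omega_D=\omega_{\Y}+\sum\nolimits'\tfrac i{2\pi}\,\partial h_j\wedge\bar\partial h_j .$$
We have $1\le H\le C\lambda$ on $X_t$. Since $D$ is not a component of $F$, we also have $\psi\ge\phi-CH$.

\begin{lem}\label{lem volumes}
On $X_t$ we have $\omega_{\Y}^n\le Ce^\kappa$ and $\omega_D^n\ge c\,e^\kappa$.
\end{lem}
\begin{proof}
Near a point of $\Y_0$ choose coordinates with $t=z_0^{b_0}\cdots z_d^{b_d}$, numbered so that $D=\{z_0=0\}$ if $D$ passes through the point. Set $\alpha_j=dz_j/z_j$ for $1\le j\le d$ and $\alpha_j=dz_j$ for $d<j\le n$. These forms give a coframe on $X_t$, and their wedge product is a generator of $K^{\log}_{\Y}$. The form $\alpha=\sum_ji\alpha_j\wedge\bar\alpha_j$ therefore satisfies $c\,e^\kappa\le\alpha^n\le Ce^\kappa$.

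On $X_t$ we have $b_0dz_0=-z_0\sum_{1\le j\le d}b_j\alpha_j$. Each $dz_j$ is thus a bounded combination of $\alpha_1,\dots,\alpha_n$, which gives $\omega_{\Y}\le C\alpha$. For $1\le j\le d$ the form $\partial h_j-\alpha_j$ is smooth on $\Y$, which gives $\alpha\le C\omega_D$.
\end{proof}

\subsection{The upper bound}
\begin{prop}\label{prop upper}
For $s\in[0,S]$ we have $\phi_{t,s}\le\phi+s\kappa+Cs$ and $\phi_{t,s}\le\chi_s+C$.
\end{prop}
\begin{proof}
Consider a maximum point of $\phi_{t,s}-\phi-s\kappa-C_1s$ on $X_t\times[0,S]$. There we have $\omega_{t,s}\le dd^c(\phi+s\kappa)\le C\omega_{\Y}$, hence $\partial_s\phi_{t,s}\le\kappa+C$ by lemma \ref{lem volumes}. If $C_1$ is large, this forces $s=0$, and the first bound follows.

For the second, let $s\in[s_i,s_{i+1}]$ and let $q:\Y\to\W$ be the contraction attached to the interior of this interval. The image $Z$ of the exceptional locus of $q$ lies in $\W_0$, and $\dim Z\le n-1$ because $\W$ is normal. The first bound and \eqref{eq chi} give
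$$\phi_{t,s}-\chi_s\le-\sum_jm_j(s)h_j+C .$$
Since $N_s$ is $q$-exceptional, the right-hand side is uniformly bounded on compact subsets of $\W\setminus Z$.

Now let $x\in Z$. The bundles $P_{s_i}$ and $P_{s_{i+1}}$ descend to $\Q$-line bundles on $\W$. Trivializing multiples of them near $x$ gives a frame of $P_s$ for each $s$ in the interval. In this frame the weight of $\chi_s$ is uniformly bounded, and the weight of $\phi_{t,s}$ is a psh function on an open subset of $X_t$. By lemma \ref{lem max}, this function is uniformly bounded from above near $x$. We conclude by compactness of $Z$.
\end{proof}

\subsection{The lower bound}
We fix $D$ as in section \ref{sec ref}. The idea of allowing small poles along all components but one appears in Song's estimates for Kähler-Einstein metrics \cite{Song}.

\begin{prop}\label{prop lower}
There is a constant $C$ with the following property. Let $\eps\in(0,1]$ and $s\in(0,S]$, and let $\xi$ be a smooth psh metric on $(L+sK)_{|X_t}$ such that $\xi\le\phi+s\kappa-\eps H$. Then
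$$\phi_{t,s}\ge\xi+s(2n\log\eps-C).$$
\end{prop}
\begin{proof}
For $\gamma\in(0,1]$ consider the metric
$$\tilde\phi=(1-\gamma)\phi+\gamma\psi+\delta\sum\nolimits'(e^{\gamma h_j}-1)$$
on $L_{|X_t}$, where $\delta>0$ is a constant to be chosen. Since $\gamma h_j\le e^{\gamma h_j}-1\le0$, we have $\phi-C\gamma H\le\tilde\phi\le\phi$. Moreover
$$dd^ce^{\gamma h_j}=\gamma^2e^{\gamma h_j}\tfrac i{2\pi}\,\partial h_j\wedge\bar\partial h_j+\gamma e^{\gamma h_j}dd^ch_j,$$
and the last term is at least $-C\gamma\,\omega_{\Y}$. We can thus fix $\delta$, independently of $\gamma$, so that
$$dd^c\tilde\phi\ge\tfrac\gamma2\,\omega_{\Y}+\delta\gamma^2\sum\nolimits'e^{\gamma h_j}\tfrac i{2\pi}\,\partial h_j\wedge\bar\partial h_j\ge c\,\gamma^2e^{-\gamma H}\omega_D .$$
By lemma \ref{lem volumes} there is a constant $C_2\ge1$ such that
$$\tilde\phi+s\log(dd^c\tilde\phi)^n\ge\phi+s\kappa-C_2\gamma H+s(2n\log\gamma-C_2).$$
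We take $\gamma=\eps/C_2$ and apply lemma \ref{lem affine} to $\xi+s(2n\log\gamma-C_2)$.
\end{proof}

\subsection{Proof of theorems A and B}
\begin{proof}[Proof of theorem B]
The description of $\phi_s^{\NA}$ is prop. \ref{prop env}, and the upper bound is prop. \ref{prop upper}. By \eqref{eq chi} we have $\chi_s\le\phi+s\kappa+C$, and $H\le C\lambda$ on $X_t$. Prop. \ref{prop lower} therefore applies with $\eps=\lambda^{-1}$ and $\xi=\chi_s-C$, and gives the lower bound.
\end{proof}

\begin{proof}[Proof of theorem A]
Fix a rational $S<T$ and $\eps>0$. By lemma \ref{lem dense} there is a polarized lc model $(\X,\Ld)$ with $|\phi^{\NA}-\phi_{\Ld}|\le\eps$. By prop. \ref{prop env},
$$|\phi_s^{\NA}-\phi_{\Ld^{(s)}}|\le\eps\qquad\text{for all }s\in[0,S].$$
As $\eps$ is arbitrary, $\phi_s^{\NA}\in\CPSH(L+sK)$.

Choose a smooth metric $\phi'$ on $\Ld$ with Kähler curvature, and let $\phi'_{t,s}$ be the corresponding flows. By \eqref{eq limsup} we have $|\phi_t-\phi'|\le2\eps\lambda$ on $X_t$ for small $t$, so $|\phi_{t,s}-\phi'_{t,s}|\le2\eps\lambda$ by \eqref{eq contr}. Together with theorem B, this gives
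$$|\phi_{t,s}-\chi_s|\le3\eps\lambda$$
on $X_t\times[0,S]$ for small $t$. Since $\chi_s$ converges to $\phi_{\Ld^{(s)}}$ uniformly in $s$, and $\eps$ is arbitrary, $\phi_{t,s}$ converges to $\phi_s^{\NA}$ uniformly in $s\in[0,S]$. The convergence of measures follows from lemma \ref{lem MA}.
\end{proof}

\begin{rem}\label{rem sharp}
Suppose that $\X$ is snc and that $d+1$ components of $\X_0$ meet. For small $S$ we may take $\Y=\X$ and $N_s=0$. The coordinates of lemma \ref{lem volumes} show that $\int_{X_t}e^\kappa\ge c\lambda^d$. If $\nu_t$ is the probability measure proportional to $e^\kappa$, Jensen's inequality gives
$$\frac d{ds}\int_{X_t}(\phi_{t,s}-\phi-s\kappa)\,d\nu_t\le\log\frac{\int_{X_t}\omega_{t,s}^n}{\int_{X_t}e^\kappa}\le-d\log\lambda+C .$$
Thus $\inf_{X_t}(\phi_{t,s}-\chi_s)\le-sd\log\lambda+C$, and the order $\log\lambda$ in theorem B is attained as soon as $d\geq 1$.
\end{rem}

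\section{Convergence on the central fiber}\label{sec smooth}
\subsection{Local estimates}
We keep the setting of theorem B, and assume that $\X_0$ is reduced. By prop. \ref{prop MMP}(3), every component of $\X_0^{(s)}$ is the transform of a component of $\X_0$, so $\X_0^{(s)}$ is reduced too. We use the same letter for a component and its transforms.

For $s'$ close to $s$ there is a morphism $\X^{(s')}\to\X^{(s)}$. The set $U_s$ consists of the smooth points of $\X_0^{(s)}$ near which all these morphisms are isomorphisms. It is Zariski open and dense in $\X_0^{(s)}$.

Fix $s_*\in[0,S)$, write $q:\Y\to\W$ for $q_{s_*}$, and let $D$ be a component of $\W_0$. We set
$$Z=\W_0\setminus(U_{s_*}\cap D).$$
The variety $\W\setminus Z$ is smooth over $B$. For $s$ near $s_*$, we have over $\W\setminus Z$
\begin{equation}\label{eq P}
P_s=q^*(\Ld_{\W}+sK_{\W/B}),
\end{equation}
where $\Ld_{\W}$ is the transform of $\Ld$.

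We embed $\W$ in $\mathbb P^N\times B$, and let $\omega_{\FS}$ be the Fubini-Study form. We choose sections $\sigma_\alpha$ of some $\mathcal O(m)$ which generate the twisted ideal of $Z$, scaled so that
$$\ell:=-\log\sum_\alpha|\sigma_\alpha|^2\ge1 .$$
This function is smooth outside $Z$, where $dd^c\ell\le m\,\omega_{\FS}$.

There is a node $a$ with $\X^{(a)}=\W$ such that $\chi_a$ appears in $\chi_{s_*}$ with a positive coefficient; this is why the midpoints were included among the nodes. Hence there are a neighbourhood $J$ of $s_*$ in $[0,S]$ and $\theta_0\in(0,1]$ such that, outside $Z$,
\begin{equation}\label{eq pos}
dd^c(\chi_s-\theta\ell)\ge c\,\omega_{\FS}\qquad\text{for }s\in J,\ 0\le\theta\le\theta_0 .
\end{equation}

\begin{prop}\label{prop local}
After shrinking $J$, we have for all $s\in J$ and $\theta\in(0,\theta_0]$
$$\phi_{t,s}\ge\chi_s-\theta\ell+s(2n\log\theta-C).$$
\end{prop}
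\begin{proof}
Let $E_j\ne D$ be a component of $\Y_0$. If $q(E_j)\subset Z$, then $-h_j\le C\ell$.

Otherwise $E_j$ is exceptional, and its generic point lies over $\W\setminus Z$. By \eqref{eq P}, the derivative $m_j'(s)$ for $s$ near $s_*$ is the log discrepancy of $E_j$ with respect to $(\W,D)$. It is positive, because $\W$ and $D$ are smooth outside $Z$. If $s_*>0$, then $m_j\ge0$ to the left of $s_*$, and so $m_j\ge c$ on a neighbourhood of $s_*$.

If $s_*=0$, we can arrange that the second case does not occur. Indeed, the statement is unaffected by changing $\chi_s$ by $O(s)$. We may therefore take $S$ so small that $\Ld+SK^{\log}_{\X}$ is ample, and take for $p$ a log resolution which is an isomorphism over the smooth locus of $\X\to B$.

In all cases we obtain $\sum_jm_j(s)h_j-\theta\ell\le-c\,\theta H$ for $s$ near $s_*$. By \eqref{eq chi} and \eqref{eq pos}, prop. \ref{prop lower} applies to $\xi=\chi_s-\theta\ell-Cs$ with $\eps=c\,\theta$.
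\end{proof}

Near a point of $U_{s_*}\cap D$ we choose coordinates $(z,t)$ on $\W$, and frames of $K_{\W/B}$ and of a multiple of $\Ld_{\W}$. For each small $t\ne0$, the weight of $\phi_{t,s}$ is then a function of $(z,s)$. The smooth convergence in theorem C refers to these functions.

\begin{prop}\label{prop smooth}
Assume that $s_*>0$, and let $x\in U_{s_*}\cap D$. On a neighbourhood of $(x,s_*)$ we have $c\,\omega_{\FS}\le\omega_{t,s}\le C\omega_{\FS}$, and the weights of $\phi_{t,s}$ are bounded in every $\mathcal C^k$ norm, independently of $t$.
\end{prop}
\begin{proof}
We use Tsuji's barrier method \cite{Tsu}. Let $[s',s'']\subset J$ contain $s_*$ in its interior, and set
$$u=\phi_{t,s}-\chi_s+\theta_0\ell,\qquad\tau=\tr_{\omega_{t,s}}\omega_{\FS}.$$
Prop. \ref{prop upper}, and prop. \ref{prop local} with $\theta=\theta_0/2$, give
\begin{equation}\label{eq u}
\tfrac12\theta_0\ell-C\le u\le\theta_0\ell+C .
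\end{equation}

Time derivatives are taken from the left, so that $\partial_s\chi_s$ takes finitely many values. We claim that the function $g=\partial_s\chi_s-\log\omega_{\FS}^n$, computed along the fibers, satisfies $|g|\le C\ell$. Locally on $\Y$, the ratio $\omega_{\FS}^n/e^\kappa$ is comparable to the sum of the squared moduli of the Jacobian minors of $\Y\to\mathbb P^N$, taken in the coframe of lemma \ref{lem volumes}. These minors are holomorphic. We pass to a log resolution of the ideal they generate, of the ideal of $Z$ and of $\Y_0$. There $g=\sum_ic_i\log|y_i|^2+O(1)$ in suitable local coordinates. By \eqref{eq P}, $g$ is locally bounded over $\W\setminus Z$, so $c_i=0$ unless $\{y_i=0\}$ lies over $Z$. This proves the claim.

The arithmetic-geometric mean inequality gives $\omega_{\FS}^n\le\tau^n\omega_{t,s}^n$. With \eqref{eq pos} and $\ell\ge1$, we get
$$\Box u=\log\frac{\omega_{t,s}^n}{\omega_{\FS}^n}-g-n+\tr_{\omega_{t,s}}dd^c(\chi_s-\theta_0\ell)\ge c\,\tau-n\log\tau-C\ell\ge c'\tau-C'\ell .$$
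Let $Q=(s-s')\log\tau-\Lambda u$. By \eqref{eq schwarz}, if $\Lambda$ is a large enough constant then
$$\Box Q\le-\tau+C\ell .$$

Consider a maximum point of $Q$ on the compact set $X_t\times[s',s'']$. If it has $s>s'$, then $\tau\le C\ell$ at this point, and \eqref{eq u} gives
$$Q\le C\log(C\ell)-\tfrac12\Lambda\theta_0\ell+C\le C'.$$
If it has $s=s'$, then $Q\le C$ directly by \eqref{eq u}. So $Q\le C$ everywhere, and $(s-s')\log\tau\le C\ell$. This proves $\omega_{t,s}\ge c\,\omega_{\FS}$ near $(x,s_*)$.

By \eqref{eq P} and \eqref{eq u}, the weights of $\phi_{t,s}$ are uniformly bounded near $x$ for $s\in[s',s'']$. Hence \eqref{eq vol} gives $\omega_{t,s}^n\le C\omega_{\FS}^n$ near $(x,s_*)$, and therefore $\omega_{t,s}\le C\omega_{\FS}$.

By \cite{SW}, a Kähler-Ricci flow on a ball which is uniformly equivalent to the Euclidean metric satisfies interior bounds on all its derivatives. Elliptic estimates then bound the space derivatives of the weights, and the equation bounds their time derivatives.
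\end{proof}

\subsection{Proof of theorem C}
By prop. \ref{prop smooth} and a diagonal argument, every sequence $t\to0$ has a subsequence along which $\phi_{t,s}$ converges smoothly near each $(x,s)$ with $s>0$ and $x\in U_s$. The limit has positive curvature and solves the flow.

The limit also tends to $\phi$ locally uniformly on $U_0$ as $s\to0$. The required upper bound is the first inequality of prop. \ref{prop upper}. The lower bound follows from prop. \ref{prop local} at $s_*=0$, by letting $s\to0$ and then $\theta\to0$.

\smallskip
\emph{Step 1: the limit is unique.} Let $\phi'$ and $\phi''$ be two subsequential limits, and let $D$ be a component of $\X_0^{(s_*)}$. Then $D$ is also a divisor on $\X^{(a)}$ for some $a\in(s_*,S)$, hence on $\X^{(s)}$ for all $s\in[0,a]$, by prop. \ref{prop MMP}(4).

Only finitely many models and open sets $U_s$ occur for $s\in[0,a]$. We can thus find a non-zero section $\sigma$ of some $m\Ld_{|D}$ whose non-vanishing locus $D^\circ$ has the following property: all these models, as well as $\Y$, are isomorphic near $D^\circ$, and $D^\circ\subset U_s$ for all $s\in[0,a]$. The metric $\hat\phi=m^{-1}\log|\sigma|^2$ is flat on $D^\circ$. We scale $\sigma$ so that $\rho:=\phi-\hat\phi\ge1$. Then $\rho$ is an exhaustion function of $D^\circ$.

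We cover $[0,a]$ by finitely many intervals as in prop. \ref{prop local}. The corresponding functions $\ell$ have analytic singularities on $D\subset\Y$, and no poles on $D^\circ$. Hence $\ell\le C\rho$ by the Nullstellensatz. Props. \ref{prop upper} and \ref{prop local} now give, for every $\eta>0$,
\begin{equation}\label{eq two}
\phi'_s\le\chi_s+C,\qquad\phi''_s\ge\chi_s-\eta\rho-C_\eta\qquad\text{on }D^\circ\times[0,a].
\end{equation}

We compare the two solutions by rescaling time, a standard device for the uniqueness of weak flows (see e.g. \cite{DL}). For $\theta\in(0,1)$ and $0\le s\le(1-\theta)a$, set
$$w_s=(1-\theta)\,\phi'_{s/(1-\theta)}+\theta\hat\phi+ns\log(1-\theta).$$
Since $\hat\phi$ is flat, $w$ is again a solution of the flow on $D^\circ$, and $w_0\le\phi$.

By prop. \ref{prop MMP}(4) we have $N_s\le(1-\theta)N_{s/(1-\theta)}$. With \eqref{eq chi}, this gives
$$(1-\theta)\chi_{s/(1-\theta)}+\theta\phi\le\chi_s+C.$$
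Using \eqref{eq two} with $\eta=\theta/2$, we obtain
$$w_s-\phi''_s\le-\tfrac\theta2\,\rho+C_\theta .$$
For any $\eps>0$, the continuous function $w_s-\phi''_s-\eps s$ therefore attains its maximum on $D^\circ\times[0,(1-\theta)a]$. At a maximum point with $s>0$ we would have $dd^cw_s\le dd^c\phi''_s$, hence $\partial_s(w_s-\phi''_s-\eps s)\le-\eps$, which is impossible. So $w_s\le\phi''_s+\eps s$.

Letting $\eps$ and $\theta$ tend to $0$, we get $\phi'\le\phi''$ on $D^\circ\times[0,a)$, and equality holds by symmetry. As $D^\circ$ is dense in $U_s\cap D$, the two limits coincide. The whole family therefore converges.

\smallskip
\emph{Step 2: the volume.} Take $s=s_*>0$, and regard $D$ as a smooth divisor in $\Y$. The form $\beta=dd^c\chi_{s|D}$ is smooth and semi-positive, with
$$V:=\int_D\beta^n=\big((\Ld^{(s)})^n\cdot D\big)>0 .$$
The function $f=\phi_{0,s}-\chi_s$ is smooth and $\beta$-psh on a Zariski open subset of $D$. It is bounded from above, so it extends to a $\beta$-psh function on $D$. By \eqref{eq pos}, the function $f_0=-\theta_0\ell$ is $\beta$-psh too, and prop. \ref{prop local} gives $f\ge\eps f_0-C_\eps$ for all $\eps\in(0,1]$.

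Among $\beta$-psh functions which are locally bounded on a dense Zariski open set, a less singular function has at least as much non-pluripolar Monge-Ampère mass \cite[thm.~1.16]{BEGZ}. Since $\beta+\eps\,dd^cf_0\ge(1-\eps)\beta$, we get
$$(1-\eps)^nV\le\int_{U_s\cap D}\omega_{0,s}^n\le V .$$
Letting $\eps\to0$ proves the formula. Summing over $D$ gives $((L+sK)^n\cdot X_t)$, and the proof of theorem C is complete. \qed

\subsection{Examples}
The first example shows that the limit flow on a component is influenced by the other components.

\begin{ex}\label{ex curve}
Let $\Sigma$ be a smooth projective curve of genus $g\ge1$, let $L$ have degree $d>0$, and let $x\in\Sigma$. Let $\X$ be the blow-up of $\Sigma\times B$ at $(x,0)$, with exceptional curve $E$. We take $\Ld=L-aE$, where $a\in(0,d)$ is rational. Then $T=+\infty$ and
$$\Ld+sK^{\log}_{\X}=L+sK_\Sigma-(a-s)E .$$
Thus $\X^{(s)}=\X$ for $s<a$, and $\X^{(s)}=\Sigma\times B$ for $s\ge a$.

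For $s<a$, the limit flow lives on the punctured curves $E\setminus\{x\}$ and $\Sigma\setminus\{x\}$, with areas $a-s$ and $d-a+s(2g-1)$. For $s>a$, it is a smooth flow on the closed curve $\Sigma$, with area $d+s(2g-2)$. The flow of the log canonical pair $(\Sigma,x)$ would instead have area $d-a+s(2g-1)$ for all $s$. In the limit flow the puncture closes at time $a$, which is the initial area of the other component. This should be compared with Topping's contracting cusps \cite{Top}.
\end{ex}

\begin{ex}
Assume that $L=-K$, so that $T=1$. The program in the proof of prop. \ref{prop MMP} can be run with $S=1$, so there are finitely many surgery times. On the last model, the transform of $\Ld+K^{\log}_{\X}$ is a nef vertical divisor, hence a multiple of the central fiber by Zariski's lemma. For $s$ close to $1$, the bundle $\Ld^{(s)}$ is therefore equal to $-(1-s)K^{\log}_{\X^{(s)}}$, up to a multiple of the central fiber.

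Up to additive constants, the non-archimedean limit of the normalized flow $(1-s)^{-1}\phi_{t,s}$ is thus stationary for $s$ close to $1$. It is the metric of an anticanonical model, of the kind used in \cite{LX}.
\end{ex}

\begin{ex}
Assume that $K$ is ample and that $\X$ is semi-stable. As $K^{\log}_{\X}$ is big, the MMP with scaling terminates \cite{BCHM}. It follows that $s^{-1}\phi_s^{\NA}$ converges, as $s\to+\infty$, to the metric defined by the relative canonical bundle of the canonical model. By \cite[thm.~B]{PS}, this is the non-archimedean limit of the Kähler-Einstein metrics of the fibers.
\end{ex}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
We prove here the form of the maximum principle used in prop. \ref{prop upper}. The argument is the classical one behind Hartogs' extension theorem, applied uniformly in $t$.

\begin{lem}\label{lem max}
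Let $\W$ be a model of $X$, and let $Z\subset\W_0$ be a closed algebraic subset of dimension at most $n-1$. Let $x\in Z$, and let $V$ be a neighbourhood of $x$ in $\W$. Then there are a neighbourhood $V'\subset V$ of $x$ and a compact set $\Gamma\subset V\setminus Z$ such that
$$\sup_{V'\cap X_t}f\le\sup_{\Gamma\cap X_t}f$$
for every $t\ne0$ and every continuous psh function $f$ on $V\cap X_t$.
\end{lem}
\begin{proof}
After shrinking $V$, we may embed it as a closed analytic subset of a ball centered at $x=0$ in some $\C^N$. Since $\dim Z\le n-1$, there is a linear map $\mu:\C^N\to\C^{n-1}$ such that $x$ is isolated in $Z\cap\mu^{-1}(0)$. Choose a smaller concentric ball $\mathbb B$ whose boundary does not meet $Z\cap\mu^{-1}(0)$. For small $\delta>0$, the compact set
$$\Gamma=V\cap\partial\mathbb B\cap\{|\mu|\le\delta\}$$
is disjoint from $Z$. We set $V'=V\cap\mathbb B\cap\{|\mu|<\delta\}$.

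Let $y\in V'\cap X_t$. Every irreducible component of the analytic set $V\cap X_t\cap\{\mu=\mu(y)\}$ has positive dimension. By the maximum principle, $f(y)$ is at most the maximum of $f$ on the intersection of this set with $\partial\mathbb B$. That intersection is contained in $\Gamma\cap X_t$.
\end{proof}

\end{document}
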